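\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\g}{\mathfrak g}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cT}{{\cal T}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Vol}{Vol}

\title{Partition Functions of Supersymmetric Yang--Mills\\ Matrix Models for All Gauge Groups\\ and their Rigorous Evaluation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We evaluate the zero dimensional reductions of super Yang--Mills theory in $D=4,6,10$ as absolutely convergent integrals, for every compact semisimple gauge group and without any contour prescription. We construct a supersymmetric mass deformation whose vacua are pairs of commuting fuzzy spheres, and we prove that its massless limit is the original integral. For $SU(N)$ this proves the Green--Gutperle value $\sum_{d|N}d^{-2}$ of the IKKT integral, on which the value $\pi^2/6$ of the noncommutative ${\cal N}=4$ $U(1)$ partition function rests. For $D=4$ it proves Eager's conjectural formula. For $D=10$ we obtain a new formula for all groups, and infinite product generating functions for the orthogonal and symplectic series. Two values in the literature are corrected.
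\end{abstract}

\section{Introduction}

The exact study of reduced super Yang--Mills theories began with the direct integration of the $SU(2)$ models \cite{Yi,SS}. Green and Gutperle \cite{GG} conjectured the value $\sum_{d|N}d^{-2}$ for the $SU(N)$ IKKT integral \cite{IKKT}, and the value $N^{-2}$ was proposed for $D=4,6$ \cite{KNS}. Moore, Nekrasov and Shatashvili (MNS) \cite{MNS} obtained these numbers by a cohomological deformation. It leads to a divergent integral, which they defined by a contour prescription. Sako and Suzuki \cite{SaSu} related cohomological gauge theories in noncommutative spaces to these models, and deduced $Z=\pi^2/6$ for the ${\cal N}=4$ $U(1)$ theory from the MNS value. They left the non-abelian and the ${\cal N}=2$ cases open.

Residue prescriptions have since been applied to other groups \cite{St,Pe,Fi,HY}. For $D=4$ this led to conjectures by Pestun for the classical series \cite{Pe} and by Eager for all simple groups \cite{Ea}. For $D=10$, orthogonal and symplectic groups were treated case by case up to rank five \cite{Fi}. The original integrals are known to converge \cite{AW}. To our knowledge, however, their equality with the residues has not been proved beyond $SU(2)$. (The proof announced in \cite{OA} concerns a different quantity, the number of bound states in matrix quantum mechanics.)

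The obstacle is that the integrand decays only as a power along the commuting directions, so a small deformation can change the answer. For example, the polarized IKKT model can be localized, but its partition function diverges when the mass is removed \cite{HL,Ko}.

In this article we use a deformation which makes every boson massive and leaves two fermion components massless. The massive bosons make localization legitimate. The massless fermions allow us to remove the masses, provided that this is done in two steps. For $D=10$ the outcome is a finite sum of positive terms, one for each homomorphism $\su(2)\oplus\su(2)\to\g$ with finite centralizer. A divisor of $N$ appears as a fuzzy $S^2\times S^2$ of size $N=a\times d$.

The article is arranged as follows. Section \ref{s2} defines the model and its deformation. In section \ref{s3} we prove that the deformation does not change the partition function. In section \ref{s4} we calculate it; the main theorem is in subsection \ref{s45}. Section \ref{s5} treats the classical groups and the noncommutative theories, and section \ref{s6} is a summary. The case $D=4$ and a summation formula are given in the appendices.

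\section{Cohomological Matrix Model and its Deformation}\label{s2}

We first write the integral in the cohomological variables of \cite{HK,MNS}, and then deform it.

\subsection{Setting}

Let $G$ be a compact connected semisimple group with trivial centre, and let $\g$ be its Lie algebra, of dimension $n$ and rank $r$. An invariant inner product $(\ ,\ )$ on $\g$ defines all measures. We extend it bilinearly to $\g_{\mathbb C}$. A bar denotes conjugation with respect to $\g$, and $|x|^2=(x,\bar x)$. For $X\in\g^D$ put $|F|^2=\sum_{\mu<\nu}|[X_\mu,X_\nu]|^2$. The partition function is
\begin{equation}\label{Z}
Z_D(\g)=\frac{1}{(2\pi)^{(D-1)n/2}\Vol G}\int_{\g^D}dX\ \Pf\cD(X)\ e^{-|F|^2/2},
\qquad \cD=\Gamma^\mu\otimes\ad X_\mu .
\end{equation}
This is the usual normalization of the bulk index \cite{Yi,HY}. Let us specify the $\Gamma^\mu$.

Put $k=D-2$, $Y_1=X_{k+1}$, $Y_2=X_{k+2}$, $\phi=Y_1+iY_2$ and $B_j=(X_{2j-1}+iX_{2j})/\sqrt2$ for $j\le k/2$. The index $a$ runs from $1$ to $k$. For $D=10$ define $\cE_1,\dots,\cE_7\in\g$ by
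\begin{align}
\cE_1&=i\textstyle\sum_j[B_j,\bar B_j],&
\cE_2+i\cE_3&=2\big([B_1,B_2]+\overline{[B_3,B_4]}\big),\nonumber\\
\cE_4+i\cE_5&=2\big([B_1,B_3]+\overline{[B_4,B_2]}\big),&
\cE_6+i\cE_7&=2\big([B_1,B_4]+\overline{[B_2,B_3]}\big).\label{E}
\end{align}
For smaller $D$ we set the absent $B_j$ to zero and keep $\cE_1,\dots,\cE_{k-1}$. The Jacobi identity gives
\begin{equation}\label{Jac}
([B_1,B_2],[B_3,B_4])+([B_1,B_3],[B_4,B_2])+([B_1,B_4],[B_2,B_3])=0
\end{equation}
and $\sum_A|\cE_A|^2=\sum_{a<b}|[X_a,X_b]|^2$.

The fermions are $\Lambda=(\chi_0,\dots,\chi_{k-1};\psi_1,\dots,\psi_k)$. Let $(\cT\psi)_0=\sum_a[X_a,\psi_a]$, and let $(\cT\psi)_A$ be the variation of $\cE_A$ under $\delta X_a=\psi_a$. Then $\cT=\tau_a\otimes\ad X_a$ with real $k\times k$ matrices $\tau_a$. They satisfy $\tau_a^T\tau_b+\tau_b^T\tau_a=2\delta_{ab}$, which is the $k$-square identity. We take
\begin{equation}\label{Dirac}
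\cD=\begin{pmatrix}\ad\phi& i\cT\\ -i\cT^T&\ad\bar\phi\end{pmatrix},
\qquad\text{so that}\qquad
\Gamma^{\mu\dagger}\Gamma^\nu+\Gamma^{\nu\dagger}\Gamma^\mu=2\delta^{\mu\nu}.
\end{equation}
The sign of the Pfaffian is fixed by the complex coordinates $\chi_{2j-2}+i\chi_{2j-1}$ and $\psi_{2j-1}+i\psi_{2j}$. For $D=4$ we include an extra factor $(-1)^n$ in this convention. Until subsection \ref{s45} we assume $D=6$ or $10$.

\subsection{Deformation}

Let $J_1,J_2$ be the real generators of the rotations under which $B_1,\dots,B_4$ have the charges $(1,0)$, $(-1,0)$, $(0,1)$, $(0,-1)$. Then $\cE_4+i\cE_5$ and $\cE_6+i\cE_7$ have the charges $(1,1)$ and $(1,-1)$. The other $\cE_A$, the $Y_i$ and $\chi_0$ are neutral. The fields $\chi_A$ and the auxiliary bosons $H_A$ $(A\ge1)$ transform as $\cE_A$, and $\psi_a$ transforms as $X_a$.

Fix $0<t<1$. For $s,\epsilon\in[0,1]$ put $u=\epsilon\sqrt t$, $v=\epsilon\sqrt{1-t}$ and
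\begin{gather}
\cL_1=\ad Y_1-uJ_1,\qquad \cL_2=\ad Y_2-vJ_2,\qquad \cL=\cL_1+i\cL_2,\qquad\bar\cL=\cL_1-i\cL_2,\nonumber\\
\cE^s_2=\cE_2-sY_1,\qquad \cE^s_3=\cE_3-sY_2,\qquad \cE^s_A=\cE_A\quad(A\neq2,3).\label{Es}
\end{gather}
The rotation is a special case of the one used by MNS. We choose it so that $\cE_2+i\cE_3$ is neutral. This permits the shift (\ref{Es}), which confines both components of $\phi$. Define
\begin{gather*}
QX_a=\psi_a,\qquad Q\psi=\cL X,\qquad Q\chi_A=H_A,\qquad QH=\cL\chi,\\
QY_1=-i\chi_0,\qquad QY_2=\chi_0,\qquad Q\chi_0=[Y_1,Y_2],\\
\Psi=\tfrac12(\psi,\bar\cL X)+\tfrac12(\chi_0,[Y_1,Y_2])+\textstyle\sum_{A\ge1}(\chi_A,\tfrac12H_A+i\cE^s_A).
\end{gather*}
Here $\cL X$ involves the components $X_a$ only. We have $Q\phi=0$ and $Q^2=\cL$, so $Q^2\Psi=0$. Acting with $Q$ gives
\[
Q\Psi=\tfrac12\textstyle\sum_A(H_A+i\cE_A^s,H_A+i\cE^s_A)+V-\tfrac12(\Lambda,(\cD+\cM)\Lambda),
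\]
where
\begin{gather}
2V=|\cL_1X|^2+|\cL_2X|^2+|[Y_1,Y_2]|^2+\textstyle\sum_A|\cE^s_A|^2,\label{V}\\
(\Lambda,\cM\Lambda)=-(\chi,(uJ_1+ivJ_2)\chi)-(\psi,(uJ_1-ivJ_2)\psi)-2s(\chi_2+i\chi_3,\chi_0).\label{M}
\end{gather}
The constant $2k\times2k$ matrix $\cM$ has $2k-4$ singular values not exceeding $\epsilon$, two equal to $\sqrt2s$, and two equal to zero.

\subsection{Convergence and BRS invariance}

The potential contains cubic terms of Myers type (compare \cite{AW2}). They are controlled by
\begin{equation}\label{cubic}
|(X_\mu,[X_\nu,X_\sigma])|\le C|F|^{3/2}.
\end{equation}
To prove this, conjugate $X_\mu$ into the positive Weyl chamber. Write $X_\mu=\sum_i\alpha_i(X_\mu)\varpi_i$ with simple roots $\alpha_i$ and fundamental coweights $\varpi_i$. Let $\mathfrak m_i$ be the orthogonal complement of the centralizer of $\varpi_i$. On $\mathfrak m_i$ all singular values of $\ad X_\mu$ are at least $\alpha_i(X_\mu)$. The number $(\varpi_i,[X_\nu,X_\sigma])=([\varpi_i,X_\nu],X_\sigma)$ involves only the $\mathfrak m_i$ components, so it is bounded by $C|F|^2/\alpha_i(X_\mu)^2$. It is also bounded by $C|F|$. The geometric mean of the two bounds gives (\ref{cubic}).

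Expanding (\ref{V}) and using (\ref{cubic}), we get, uniformly in $s$ and $\epsilon$,
\begin{equation}\label{coer}
V\ge\tfrac14|F|^2+\tfrac12\textstyle\sum_\mu\ell_\mu^{-2}|X_\mu|^2-C .
\end{equation}
Here $1/\ell_\mu$ is $u$ for the components of $B_1,B_2$, is $v$ for those of $B_3,B_4$, and is $s$ for $Y_1,Y_2$. Integrating $e^{-\lambda Q\Psi}$ first over $H$ and $\Lambda$ gives, up to a constant factor,
\begin{equation}\label{Zdef}
Z(s,\epsilon;\lambda)=\frac1{\Vol G}\Big(\frac\lambda{2\pi}\Big)^{(D-1)n/2}\int dX\ \Pf(\cD+\cM)\,e^{-\lambda V}.
\end{equation}

Let $s,\epsilon>0$. The derivatives of $e^{-\lambda Q\Psi}$ in $\lambda$ and in $s$ are $Q$-exact. Each term of $Q$ is a total derivative, since its coefficient does not depend on the variable being differentiated. By (\ref{coer}) the integrands are Schwartz functions of $X$ after the $H$ integration, so no boundary term arises. Therefore {\sl for $s,\epsilon>0$ the integral (\ref{Zdef}) is independent of $\lambda$ and $s$.} We write $Z(s,\epsilon)$ for its value at $\lambda=1$, so that $Z(0,0)=Z_D(\g)$.

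\section{Massless Limit of Partition Functions}\label{s3}

This section connects the deformed integral with (\ref{Z}). We follow the induction on the rank of Austing and Wheater \cite{AW}, and make it uniform in the boson and fermion masses.

Put $\|X\|=\max_\mu|X_\mu|$. For a matrix $A$ with singular values $\sigma_j$ define $\Pi(A,\delta)=\prod_j(\sigma_j+\delta)^{1/2}$, and set
\[
\Pi_\g(X)=\Pi\big(\cD(X)+\cM,\,(1+\|X\|)^{-3}\big)\ \ge\ |\Pf(\cD+\cM)| .
\]
For the moment let $\cM$ be any antisymmetric matrix of norm at most $2$, and let $\ell_\mu\in(0,\infty]$ be arbitrary. Define $\Omega_K=\{|F|\le K,\ |X_\mu|\le\ell_\mu\ \text{for all }\mu\}$ and
\begin{equation}\label{omega}
\omega(R)=\Pi(\cM,R^{-3})\prod_{\mu=1}^D\min(R,\ell_\mu),\qquad \Sigma=1+\sum_{R=1,2,4,\dots}\omega(R).
\end{equation}
We shall prove that
\begin{equation}\label{est}
\int_{\Omega_K\cap\{R\le\|X\|\le2R\}}\Pi_\g\le C\,\omega(R)\,\Sigma^{r-1}\quad(R\ge R_0),
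\qquad\quad \int_{\Omega_K}\Pi_\g\le C\,\Sigma^r,
\end{equation}
where $C$ and $R_0$ depend only on $\g$ and $K$. The second bound follows from the first by summing over dyadic shells, since a fixed ball contributes a bounded amount. It is trivial for $\g=0$. So we assume it in rank $r-1$ and prove the first bound.

\medskip\noindent
(i) {\it Decomposition.}
After relabelling, $X_1$ is the largest matrix. By the Weyl integration formula we put it in the positive chamber, with the Jacobian $\prod_{\alpha>0}\alpha(X_1)^2$. Some simple root has $\alpha_i(X_1)\ge cR$, and we treat each $i$ separately. Write
\[
\g=\mathfrak l\oplus\mathfrak m_i,\qquad \mathfrak l={\mathbb R}\varpi_i\oplus\g',\qquad
X_\mu=x_\mu\frac{\varpi_i}{|\varpi_i|}+X'_\mu+A_\mu ,
\]
where $\g'$ is semisimple of rank $r-1$. Put $p=\dim\mathfrak m_i$. We have $A_1=0$, and $|[X_1,X_\mu]|\le K$ gives $|A_\mu|\le C/R$. The $\g'$ component of $[X_\mu,X_\nu]$ is then $[X'_\mu,X'_\nu]+O(R^{-2})$. Hence $X'$ lies in the region $\Omega_{K+1}$ of $\g'$. Also $|x_\mu|\le\min(2R,\ell_\mu)$.

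\medskip\noindent
(ii) {\it Fermions.}
With respect to $\mathfrak l\oplus\mathfrak m_i$,
\[
\cD+\cM=\begin{pmatrix}{\cal A}&{\cal B}\\ -{\cal B}^T&{\cal H}\end{pmatrix},\qquad
{\cal A}=\cM\oplus(\cD(X')+\cM),\qquad \|{\cal B}\|\le C/R .
\]
Dropping the $A_\mu$ and $\cM$ changes ${\cal H}$ by $O(1)$. By (\ref{Dirac}) the remaining operator ${\cal H}_0$ obeys ${\cal H}_0^\dagger{\cal H}_0\ge-(\ad X_1)^2-C\ge c^2R^2-C$. Thus $\|{\cal H}^{-1}\|\le C/R$ and $\|{\cal H}\|\le CR$.

Up to two block triangular factors of norm at most $2$, the matrix $\cD+\cM$ equals $({\cal A}+{\cal B}{\cal H}^{-1}{\cal B}^T)\oplus{\cal H}$. The correction to ${\cal A}$ has norm $O(R^{-3})$, so it moves each singular value by $O(R^{-3})$. Since $(1+\|X\|)^{-3}\le R^{-3}\le27(1+\|X'\|)^{-3}$, we obtain
\begin{equation}\label{step}
\Pi_\g(X)\le C\,R^{kp}\ \Pi(\cM,R^{-3})\ \Pi_{\g'}(X').
\end{equation}

\noindent
(iii) {\it Bosons.}
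The roots of $\mathfrak m_i$ contribute at most $CR^p$ to the Jacobian. The $A_\mu$ range over a volume at most $CR^{-(D-1)p}$. These powers cancel $R^{kp}$, because $k=D-2$. The $x_\mu$ integrals give $C\prod_\mu\min(R,\ell_\mu)$. The remaining roots form the Weyl Jacobian of $\g'$, so the $X'$ integral is at most $C\Sigma^{r-1}$. This proves (\ref{est}).

\medskip
Now suppose that $V\ge0$ satisfies (\ref{coer}), and that $\omega(R)\le C_0R^{-\gamma}$ for $R\ge1$ with some $\gamma>0$. On the set $\{V\le j\}$, $j=1,2,\dots$, substitute $X=b\tilde X$ with $b=C\sqrt j\ge1$. Then $\tilde X\in\Omega_1$, and $\Pi_\g(X)\le b^{kn}\Pi_\g(\tilde X)$ with $\cM$ replaced by $\cM/b$ on the right. This replacement only decreases $\omega$. Applying (\ref{est}) and summing over $j$ with the weight $e^{-(j-1)/2}$, we find
\begin{equation}\label{tail}
\int_{\|X\|\ge L}dX\ \Pi_\g(X)\,e^{-V/2}\le C\,L^{-\gamma}\qquad(L\ge1).
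\end{equation}
The constant depends on the masses only through $C_0$.

We apply this to (\ref{M}). For fixed $s>0$ and all $\epsilon\in[0,1]$,
\[
\omega(R)\le C\,s^{-2}\min(R,\epsilon^{-1})^{k}\,(\epsilon+R^{-3})^{k-2}\,R^{-3}\le C\,s^{-2}R^{-1}.
\]
The factor $R^{-3}$ comes from the two massless fermions, and we used $\min(R,\epsilon^{-1})(\epsilon+R^{-3})\le2$. For $\epsilon=0$ and all $s\in[0,1]$,
\[
\omega(R)\le C\,R^{k+2}R^{-3(k-1)}\le C\,R^{-3}.
\]
In each case (\ref{tail}) makes the tails uniformly small. On bounded sets the integrand is jointly continuous in $X$ and the parameters. We have therefore proved the following.

\medskip\noindent
{\bf Proposition}\\
{\sl The integral (\ref{Z}) converges absolutely, and}
\begin{equation}\label{lim}
Z_D(\g)=\lim_{s\to0}\ \lim_{\epsilon\to0}\ Z(s,\epsilon).
\end{equation}

If all fields had masses of the same order $\epsilon$, then $\omega(1/\epsilon)$ would be of order $\epsilon^{-2}$. This matches the divergence $\epsilon^{-2(N-1)}$ of the polarized model found in \cite{Ko}.

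\section{Calculation of the Partition Function}\label{s4}

We now evaluate (\ref{Zdef}) for $s,\epsilon>0$ by letting $\lambda\to\infty$. We find the vacua, show that they are nondegenerate, perform the Gaussian integral and determine its sign. The formulas are written for $D=10$. For $D=6$ one omits the second $\su(2)$.

\subsection{Moduli space of vacua}

Put $P_1=2[B_1,B_2]-sY_1$ and $P_2=2[B_3,B_4]+isY_2$, so that $\cE^s_2+i\cE^s_3=P_1+\bar P_2$. By (\ref{Jac}),
\begin{align}
\sum_A|\cE^s_A|^2={}&|\cE_1|^2+|P_1|^2+|P_2|^2+4\sum_{i=1,2}\ \sum_{j=3,4}|[B_i,B_j]|^2\nonumber\\
&+4s\,{\rm Re}\big\{i([Y_2,B_1],B_2)-([Y_1,B_3],B_4)\big\}.\label{squares}
\end{align}
At a zero of $V$ we have $\cL_1X=\cL_2X=0$, so the second line vanishes. Hence every square in the first line vanishes. Write
\begin{align}
Y_1&=iu\,h_1,&(B_1,B_2)&=\sqrt{isu/2}\ (e_1,f_1),\nonumber\\
Y_2&=iv\,h_2,&(B_3,B_4)&=\sqrt{sv/2}\ (e_2,f_2).\label{vac}
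\end{align}
The equations other than $\cE_1=0$ say that the two triples commute with each other and that
\[
[h_i,e_i]=e_i,\qquad [h_i,f_i]=-f_i,\qquad [e_i,f_i]=h_i .
\]
So they define a homomorphism $\mathfrak{sl}_2\oplus\mathfrak{sl}_2\to\g_{\mathbb C}$. (For $D=6$, $P_2=0$ gives $Y_2=0$.)

By conjugacy of maximal compact subgroups, this homomorphism is $G_{\mathbb C}$-conjugate to the complexification of some $\rho:\su(2)\oplus\su(2)\to\g$. For $\rho$ we have $\bar h_i=-h_i$ and $\bar e_i=-f_i$, so $\rho$ gives a zero of $V$. For both solutions the tuple $(B_j,Y_i)$ is a zero of the moment map $\sum[B_j,\bar B_j]+\sum[Y_i,\bar Y_i]$. By the Kempf--Ness theorem \cite{KN}, two such zeros in one $G_{\mathbb C}$-orbit are $G$-conjugate.

Thus the zero set of $V$ is the union of the orbits $G/C(\rho)$. Here $\rho$ runs over the finitely many conjugacy classes of homomorphisms, and $C(\rho)$ is the centralizer of $\rho$ in $G$.

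\subsection{Absence of zero modes}\label{s42}

Fix a vacuum. The operators $\cL_1,\cL_2$ commute and are antisymmetric. We call their common kernel the {\it weight zero} part. Let $(x_a,y_1,y_2)$ be a null vector of the Hessian $V''$, and let $b_j$ be the variation of $B_j$. We show that this vector is a gauge direction.

The linearized equation $[Y_1,y_2]=[Y_2,y_1]$ shows that the nonzero weight part of $(y_1,y_2)$ is pure gauge. After subtracting a gauge direction, the $y_i$ have weight zero. The two terms of the equation $\cL_ix+[y_i,X]=0$ are then orthogonal, so both vanish. Thus $x$ has weight zero and the $y_i$ commute with $\rho$.

It follows that along the line $(X+\tau x,Y+\tau y)$ the second line of (\ref{squares}) is $O(\tau^3)$. The left side is $O(\tau^4)$. Hence the linearizations of $\cE_1$, $P_1$, $P_2$ and of the mixed commutators all vanish. Pairing $\delta P_i=0$ with $y_i$ gives $y_i=0$.

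Now $b$ is a first order deformation of the homomorphism. By Whitehead's lemma, $b_j=[\xi+i\xi',B_j]$ for some $\xi,\xi'\in\g$ commuting with $Y_1,Y_2$. Finally $0=(\xi',\delta\cE_1)=2\sum_j|[\xi',B_j]|^2$. So only the gauge direction $\xi$ remains.

\subsection{Gaussian integral}

Laplace's method now applies to (\ref{Zdef}). The orbit of $\rho$ has codimension $(D-1)n+\dim C(\rho)$, so it contributes $O(\lambda^{-\dim C(\rho)/2})$. Only finite centralizers survive. Let ${\cal G}\xi=([\xi,X_\mu])_\mu$. Such an orbit has the volume $\Vol G\,\det({\cal G}^T{\cal G})^{1/2}/|C(\rho)|$. Therefore
\begin{equation}\label{loc}
Z(s,\epsilon)=\sum_{\rho:\ |C(\rho)|<\infty}\frac{w_\rho(s)}{|C(\rho)|},\qquad
w_\rho(s)=\frac{\Pf(\cD+\cM)\ \det({\cal G}^T{\cal G})}{\det(V''+{\cal G}{\cal G}^T)^{1/2}} .
\end{equation}
The left side is independent of $s$, so we may let $s\to0$ in each term.

Decompose $\g_{\mathbb C}$ under $\rho$ into irreducible summands of spins $(j_1,j_2)$. None of them is $(0,0)$. Let $\ch\g=\sum d_{p_1p_2}q_1^{p_1}q_2^{p_2}$ count the eigenvalues $(p_1,p_2)$ of $(h_1,h_2)$. Let $U$ and $W$ be the spaces of the $\psi_a$ and of the $\chi_0,\dots,\chi_{k-1}$, with the complex structures chosen in section \ref{s2}. They split into complex lines on which $(\cL_1,\cL_2)$ act as $(up_1,vp_2)$ times the complex structure. Counting these lines in the same way, we find
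\begin{align}
\ch W-\ch U&=\ch\g\cdot\big(2+q_1^{-1}q_2^{-1}+q_1^{-1}q_2-q_1-q_1^{-1}-q_2-q_2^{-1}\big)\nonumber\\
&=\sum_{(j_1,j_2)}(q_1^{j_1}-q_1^{-j_1-1})(q_2^{j_2}+q_2^{-j_2}-q_2^{j_2+1}-q_2^{-j_2-1})\nonumber\\
&\qquad+\ch\g\cdot(q_1^{-1}-q_1).\label{char}
\end{align}
There is no constant term, so the weight zero parts $U_0$ and $W_0$ have equal dimension. All operators in (\ref{loc}) preserve the splitting into zero and nonzero weights.

\medskip\noindent
(i) {\it Weight zero.}
Let $\cT_0:U_0\to W_0$ be the restriction of $\cT$. A vector in its kernel is a zero mode orthogonal to the gauge orbit, so $\cT_0$ is invertible by subsection \ref{s42}. The $\psi\psi$ block of $\cD+\cM$ vanishes here, and the Pfaffian equals the real determinant $\det\cT_0$. Let $\Delta_0$ be the restriction of ${\cal G}^T{\cal G}$. The quadratic form of $V''+{\cal G}{\cal G}^T$ is
\[
(y_1,\Delta_0y_1)+(y_2,\Delta_0y_2)+|\cT_0x-s(0,0,y_1,y_2,0,\dots)|^2 ,
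\]
with determinant $(\det\Delta_0\det\cT_0)^2$. So this sector contributes ${\rm sgn}\det\cT_0$.

\medskip\noindent
(ii) {\it Nonzero weights.}
As $s\to0$ the $B_j$ in (\ref{vac}) tend to zero. Then $\cD+\cM$ tends to $\cL\oplus\bar\cL$, while ${\cal G}^T{\cal G}$ and $V''+{\cal G}{\cal G}^T$ tend to $-\cL_1^2-\cL_2^2$. The $y_i$ cancel $\det({\cal G}^T{\cal G})$. Put $z=up_1+ivp_2$. A line of $W$ contributes $-z$, and a line of $U$ contributes $-\bar z/|z|^2=-1/z$. The minus signs cancel, since the numbers of lines are equal. So we must multiply the nonzero $z$ with the multiplicities given by (\ref{char}).

Put $g(a,b)=ta^2+(1-t)b^2$. The sum in (\ref{char}) gives the product over all summands of
\begin{equation}\label{w}
w(j_1,j_2)=\frac{g(j_1,j_2)\ g(j_1+1,j_2+1)}{g(j_1+1,j_2)\ g(j_1,j_2+1)} .
\end{equation}
The last term of (\ref{char}) pairs each $z$ with $-z$, and gives $(-1)^{n-d_{10}}$.

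For $D=6$ we have instead $\ch W-\ch U=\sum_j(q_1^j+q_1^{-j}-q_1^{j+1}-q_1^{-j-1})$. This gives $\prod_jj^2/(j+1)^2$.

\subsection{Determination of the sign}

The map $\cT_0$ is a direct sum over the summands with both spins integral. On $U_0$ the variations $b_1,\dots,b_4$ have the $(h_1,h_2)$ eigenvalues $(1,0)$, $(-1,0)$, $(0,1)$, $(0,-1)$. Write $\cT_0=\cT'+\cT''$, where $\cT''$ comes from the conjugated commutators in (\ref{E}). The complex linear part is
\[
\cT'b=2\Big(\textstyle\sum_j[\bar B_j,b_j]\ ;\ [B_1,b_j]+[b_1,B_j],\ j=2,3,4\Big).
\]
The second order term of (\ref{Jac}) shows that $\cT'b$ and $\cT''b$ are orthogonal, because $(h_2,[b_1,b_2])=(h_1,[b_3,b_4])=0$ on $U_0$.

Consider a summand with $j_1\ge1$, and suppose $\cT'b=0$. We can write $b_1=[\xi,B_1]$ with $\xi$ of weight zero. Then $\ad B_1$ kills $b_j-[\xi,B_j]$ for $j=2,3,4$. It is injective on these eigenspaces, so $b=[\xi,B]$. Pairing the first component of $\cT'b$ with $\bar\xi$ gives $b=0$. By orthogonality, $\cT'+\theta\cT''$ is then invertible for $0\le\theta\le1$. At $\theta=0$ it is complex linear. So its determinant is positive. This also settles $D=6$, where $\cT''=0$.

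On a summand with $j_1=0$ we have $\cT_0b=2\big(\sum_j[\bar B_j,b_j],\ \overline{\delta[B_3,B_4]}\,\big)$. This is an invertible complex linear map of ${\mathbb C}^2$ followed by conjugation of one coordinate, so its determinant is negative. There are $d_{00}-d_{10}$ such summands.

The total sign for $D=10$ is $(-1)^{n-d_{10}}(-1)^{d_{00}-d_{10}}$. It equals $+1$, because the $n-d_{00}$ nonzero weights of $\g_{\mathbb C}$ occur in opposite pairs.

\subsection{Results and remarks}\label{s45}

The value just found for (\ref{loc}) does not depend on $\epsilon$. Together with (\ref{lim}), and with appendix \ref{A} for $D=4$, this gives our main result.

\medskip\noindent
{\bf Theorem}\\
{\sl Let $G$ be any compact connected semisimple group with trivial centre. The integrals (\ref{Z}) are
\begin{align}
Z_{10}(\g)&=\sum_{\rho:\ \su(2)\oplus\su(2)\to\g}\ \frac1{|C(\rho)|}\prod_{(j_1,j_2)}w(j_1,j_2),\label{Z10}\\
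Z_4(\g)=Z_6(\g)&=\sum_{\rho:\ \su(2)\to\g}\ \frac1{|C(\rho)|}\prod_j\Big(\frac j{j+1}\Big)^2 .\label{Z6}
\end{align}
The sums run over the $G$-conjugacy classes of homomorphisms, not necessarily injective, with finite centralizer. The products run over the irreducible summands of $\g_{\mathbb C}$. The factor $w$ is given by (\ref{w}) with any $t\in(0,1)$.}

\medskip
In particular, all these integrals are positive rational numbers. The classes in (\ref{Z6}) correspond to the distinguished nilpotent orbits, and for $D=4$ this is the formula conjectured by Eager \cite{Ea}.

For any compact Lie group $H$, let $z_{10}(H)$ and $z_6(H)$ denote the sums (\ref{Z10}) and (\ref{Z6}) with conjugacy and centralizers taken in $H$. If the Lie algebra $\mathfrak h$ is semisimple, orbit counting gives
\begin{equation}\label{zZ}
Z_D(\mathfrak h)=|\pi_0(H)|\ |{\rm Centre}(H^0)|\ z_D(H).
\end{equation}
As $t\to0$, the factor $w(j_1,j_2)$ tends to $1$ if $j_2>0$, and to $j_1^2/(j_1+1)^2$ if $j_2=0$. The summands with $j_2=0$ make up the centralizer of the second $\su(2)$. Hence
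\begin{equation}\label{rec}
z_{10}(H)=\sum_{\rho_2:\ \su(2)\to\mathfrak h}z_6\big(C_H(\rho_2)\big),
\end{equation}
where the sum is over all conjugacy classes. A structure of this kind was suggested by the mass deformation arguments of \cite{MNS,KS}. For example, the five centralizers in $G_2$ are $G_2$, $SU(2)$, $SU(2)$, $S_3$ and $1$. They give
\[
Z_{10}(\g_2)=\frac{151}{864}+\frac18+\frac18+\frac16+1=\frac{1375}{864},
\]
in agreement with the residue calculation \cite{St,Fi}.

\section{Classical Groups and Noncommutative Theories}\label{s5}

Here we carry out the sums for the three classical series.

\subsection{Unitary groups}

For $\su(N)$ the centralizer is finite exactly when ${\mathbb C}^N$ is irreducible, and then it is trivial. In (\ref{Z6}) the spins are $j=1,\dots,N-1$. In (\ref{Z10}) we have ${\mathbb C}^N={\mathbb C}^a\otimes{\mathbb C}^d$, and the spins are the integers $0\le j_1<a$, $0\le j_2<d$ other than $(0,0)$. The product telescopes to
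\[
\frac{g(a,d)\,g(1,0)\,g(0,1)}{g(a,0)\,g(0,d)\,g(1,1)}=\frac t{d^2}+\frac{1-t}{a^2}.
\]
Summing over $ad=N$, we obtain
\begin{equation}\label{SUN}
Z_{10}(\su(N))=\sum_{d|N}\frac1{d^2},\qquad Z_6(\su(N))=Z_4(\su(N))=\frac1{N^2}.
\end{equation}

Sako and Suzuki \cite{SaSu} define the noncommutative partition function as follows. They take the large noncommutativity limit, truncate the Fock space to dimension $N$, and normalize the trace sector to $1$. They then let $N\to\infty$ in such a way that every integer eventually divides $N$. We take these steps as the definition. For the gauge group $U(M)$ the traceless sector is (\ref{Z}) with $\g=\su(MN)$. The ${\cal N}=4$ and ${\cal N}=2$ theories in four dimensions give $D=10$ and $D=6$. So (\ref{SUN}) gives, for every $M$,
\[
Z^{U(M)}_{{\cal N}=4}=\lim\sum_{d|MN}\frac1{d^2}=\frac{\pi^2}6,\qquad
Z^{U(M)}_{{\cal N}=2}=\lim\frac1{(MN)^2}=0 .
\]
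The first formula with $M=1$ is their result. It no longer depends on the MNS prescription.

\subsection{Orthogonal and symplectic groups}

Let $Sp(N)$, with $N$ even, consist of $N\times N$ matrices. An $\su(2)$ in $Sp(N)$ has finite centralizer exactly when ${\mathbb C}^N$ is a sum of irreducible representations of distinct even dimensions $d$. For $O(N)$ the dimensions must be distinct and odd. Each summand contributes a factor $\{\pm1\}$ to the centralizer.

In (\ref{Z6}), the tensor product of two summands gives $(d-d')^2/(d+d')^2$. The symmetric square for even $d$ gives $((d-1)!!/d!!)^2$. The exterior square for odd $d$ gives $((d-2)!!/(d-1)!!)^2$. The two sums are therefore the cases $\beta=0$ and $\beta=1$ of the identity (\ref{sum}) in appendix \ref{B}:
\begin{equation}\label{gen6}
\sum_Nz_6(Sp(N))\,q^N=\frac1{(1-q^2)^{1/8}},\qquad
\sum_Nz_6(O(N))\,q^N=\frac{(1+q)^{1/2}}{(1-q^2)^{1/8}} .
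\end{equation}
The first is the symplectic formula conjectured by Pestun \cite{Pe}.

Now let $\rho_2$ contain the $d$-dimensional representation $n_d$ times. Its centralizer in $Sp(N)$ is $\prod_{d\ \rm odd}Sp(n_d)\times\prod_{d\ \rm even}O(n_d)$. In $O(N)$ the parities are exchanged. From (\ref{rec}) and (\ref{gen6}) we conclude
\begin{align}
\sum_Nz_{10}(Sp(N))\,q^N&=\prod_{d\ge1}\frac{(1+q^{2d})^{1/2}}{(1-q^{2d})^{1/8}},\label{genSp}\\
\sum_Nz_{10}(O(N))\,q^N&=\prod_{d\ge1}\frac{(1+q^{2d-1})^{1/2}}{(1-q^{2d})^{1/8}}.\label{genO}
\end{align}
By (\ref{zZ}), $Z_D=2z_D$ for $Sp(N)$ and for $O(N)$ with odd $N\ge3$, while $Z_D=4z_D$ for $O(N)$ with even $N\ge4$. Related expressions for the twisted partition functions of the quantum mechanics, obtained by path integral arguments, are found in \cite{LY,HY}.

Expanding the products gives the following values of $Z_{10}$.
\[
\renewcommand{\arraystretch}{1.5}
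\begin{array}{ccccc|ccc}
SO(7)&SO(8)&SO(9)&SO(10)&SO(11)&Sp(6)&Sp(8)&Sp(10)\\ \hline
\frac{325}{256}&\frac{6885}{2048}&\frac{15925}{8192}&\frac{3025}{1024}&\frac{59049}{32768}&
\frac{1175}{512}&\frac{34475}{16384}&\frac{411723}{131072}
\end{array}
\]
The first six agree with the residue calculations listed in \cite{Fi}. The last two do not: that paper gives $42667/16384$ and $583755/131072$. It reports a failed cross-check for $Sp(8)$ and no cross-check for $Sp(10)$. By the theorem, those two numbers are not the values of the integrals.

\section{Conclusions and Discussions}\label{s6}

We have evaluated the supersymmetric Yang--Mills integrals in $D=4,6,10$ for all compact semisimple groups. The deformation (\ref{Es}) has a compact and nondegenerate set of vacua, and the estimate (\ref{est}) shows that it can be removed without a contribution from the flat directions. The unitary case proves the formula used in \cite{SaSu} and extends their calculation to $U(M)$ and to ${\cal N}=2$.

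Some problems remain. Our theorem concerns finite matrices. It does not decide which large $N$ limit represents the continuum noncommutative theory, and it does not include the term $\int F\wedge F$. Also, the independence of (\ref{Z10}) from $t$ is a nontrivial identity in Lie theory, which we obtained from the integral. An algebraic proof for general $\g$ would be of interest.

\appendix
\section{Reduction from $D=6$ to $D=4$}\label{A}

Take $D=6$ and $s=\epsilon=0$. Replace $\cE_2+i\cE_3$ by $2[B_1,B_2]+\sqrt2m\bar B_2$, and call the resulting integral $Z(m)$. In four dimensional ${\cal N}=1$ language this is the usual superpotential mass for the adjoint chiral field $B_2$. The gauge field is $A=(X_1,X_2,Y_1,Y_2)$. We have
\[
V=\tfrac12|F|^2+\tfrac12m^2(|X_3|^2+|X_4|^2),\qquad
\cM=m\begin{pmatrix}0&i\nu\\-i\nu^T&0\end{pmatrix},\qquad \nu={\rm diag}(0,0,1,-1).
\]
Take $\ell_3=\ell_4=1/m$ and the other $\ell_\mu$ infinite. Then $\omega(R)\le4R^{-2}$ for all $m\ge0$.

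\medskip\noindent
(i) {\it Uniform estimate.}
We must extend (\ref{est}) to $m>2$, under the condition $\ell_3,\ell_4\le1/m$. For $\mu\ne3,4$ we have $\Gamma^{\mu\dagger}\cM=\cM^\dagger\Gamma^\mu$. For the $Y_i$ this holds because $\cM$ is Hermitian and off-diagonal. For $\mu=1,2$ it holds because $\tau_\mu\nu^T$ and $\tau_\mu^T\nu$ are symmetric, being plane reflections. Hence
\[
(\cD+\cM)^\dagger(\cD+\cM)=-\textstyle\sum_\mu(\ad X_\mu)^2+\cM^\dagger\cM+O\big(|F|+m|X_3|+m|X_4|\big).
\]
The error is bounded, so $\|{\cal H}^{-1}\|\le C/R$ still holds.

Since $\cM$ has rank four, half of the singular values of ${\cal H}$ are $O(R)$ and the others are $O(R+m)$. So (\ref{step}) acquires a factor $(1+m/R)^{2p}$. It is cancelled in step (iii), because the $\mathfrak m_i$ components of $X_3$ and $X_4$ are now $O(1/(R+m))$. In a fixed ball, the bound $\Pi_\g\le Cm^{2n}$ is cancelled by the volume available to $X_3,X_4$. Thus (\ref{tail}) holds with $\gamma=2$, uniformly in $m\ge0$.

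\medskip\noindent
(ii) {\it The two limits.}
It follows that $Z(m)\to Z_6$ as $m\to0$. For $m\to\infty$, rescale $X_3,X_4$ by $1/m$. Then $m^{-2n}\Pf(\cD+\cM)$ tends to $(-1)^n$ times the Pfaffian of (\ref{Dirac}) for $D=4$. The rescaled fields give a Gaussian factor $(2\pi)^n$. By dominated convergence for bounded $A$, and by (i) elsewhere, $Z(m)\to Z_4$.

\medskip\noindent
(iii) {\it Independence of $m$.}
We use the two chiral supercharges $Q_1,Q_2$ of the ${\cal N}=1$ action in Wess--Zumino gauge \cite{WB}, with the auxiliary fields integrated first. They preserve the action $S$ and the measure. They map $A$ linearly to the gaugino $\bar\lambda$, and they annihilate $\bar\lambda$. The derivative $\partial_mS$ is a multiple of $Q_1Q_2(B_2,B_2)$ plus the corresponding antichiral term, which is treated in the same way.

Insert a smooth invariant cut off $\kappa(A/L)$, compactly supported and equal to $1$ near the origin. Call the result $Z_L(m)$. Integrating by parts twice turns the insertion in $\partial_mZ_L$ into $(B_2,B_2)\,Q_1Q_2\kappa$. The factor $Q_1Q_2\kappa$ is bilinear in $\bar\lambda$, with coefficients $O(L^{-2})$ supported where $|A|$ is of order $L$.

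The fermion integral is now a combination of Pfaffian minors with two rows and columns removed. Each is at most $(1+\|X\|)^3\Pi_\g$. For $m$ in a compact subset of $(0,\infty)$, powers of $|B_2|$ are absorbed by $e^{-V/2}$. So (\ref{tail}) gives
\[
|\partial_mZ_L|\le C\,L^{-2}\cdot L^3\cdot L^{-2}\ \longrightarrow\ 0 .
\]
Therefore $Z(m)$ is constant, and $Z_4=Z_6$.

\section{A Summation Formula}\label{B}

For a sequence $a_1,a_2,\dots$ define the formal power series
\[
\tau[a]=\sum_I\ \prod_{d\in I}a_dq^d\prod_{d<d'\in I}\Big(\frac{d-d'}{d+d'}\Big)^2,
\]
where $I$ runs over the finite sets of positive integers. We show that
\begin{equation}\label{sum}
\tau[a]=\frac{(1+q)^{\beta^2/2}}{(1-q^2)^{1/8}}\qquad\text{for}\qquad
a_d=\frac12\Big(\frac{(\beta-d+1)(\beta-d+3)\cdots(\beta+d-1)}{d!}\Big)^2 .
\end{equation}
The case $\beta=0$ is also contained in Borodin's work on strict partitions \cite{Bo}.

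Put $q=e^{-2x}$. By the multi-soliton formula \cite{KM,Hi}, applied order by order in $q$, the function
\[
\varphi(\kappa)=e^{-\kappa x}\ \tau\Big[a_d\,\frac{\kappa-d}{\kappa+d}\Big]\Big/\tau[a]
\]
solves $-\varphi''+{\cal U}\varphi=-\kappa^2\varphi$ with ${\cal U}=-2(\log\tau)''$. Its definition shows that
\begin{equation}\label{res}
{\rm Res}_{\kappa=-d}\ \varphi(\kappa)=-2d\,a_d\,\varphi(d).
\end{equation}

The coefficient of $q^d$ in $\tau[a]$ is $a_d$ plus a polynomial in $a_1,\dots,a_{d-1}$. So there is exactly one sequence $a$ for which $\tau[a]$ is the function in (\ref{sum}), and we only need to identify it. For that function,
\[
{\cal U}=-\frac1{4\sinh^2x}-\frac{\beta^2-1/4}{\cosh^2x}.
\]
This is the equation of the Jacobi functions with parameters $(0,\beta)$. For generic $\kappa$ its solution of the form $e^{-\kappa x}(1+O(q))$ is unique as a series in $q$. By the connection formula \cite{Koo}, the combination $c(\kappa)\varphi(-\kappa)+c(-\kappa)\varphi(\kappa)$ is entire in $\kappa$, where
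\[
c(\kappa)=\frac{2^{-\kappa}\,\Gamma(\kappa)}{\Gamma\big(\frac{\kappa+1+\beta}2\big)\Gamma\big(\frac{\kappa+1-\beta}2\big)} .
\]
By (\ref{res}), the cancellation of the pole at $\kappa=d$ gives
\[
2d\,a_d=-\frac{{\rm Res}_{\kappa=d}\ c(-\kappa)}{c(d)}
=\frac{\big((\beta-d+1)(\beta-d+3)\cdots(\beta+d-1)\big)^2}{d!\,(d-1)!}
\]
for generic $\beta$. Both ends are polynomials in $\beta$, so (\ref{sum}) holds for all $\beta$.

\end{document}
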